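\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\mathrm{End}}

\begin{document}
\title{On the linearity problem for mapping class groups below exponential dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brendle and Hamidi-Tehrani showed that the nonlinear groups of Formanek and Procesi do not embed in mapping class groups. We first strengthen their theorem. We then show that the conclusion which Formanek and Procesi draw from those groups holds nevertheless, for the whole Torelli group, up to an exponential dimension. In genus $g\ge4$, every projective representation of dimension less than $2^g$ lifts to a linear one whose composition factors are rational representations of $\Sp_{2g}(\C)$. Both $2^g$ and $4$ are sharp. For linear representations the same holds below $3^{g-6}$, and the base $3$ is sharp. Thus a faithful representation must have dimension exponential in the genus.
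\end{abstract}
\maketitle

\section{Introduction}

Let $\M_{g,b,n}$ be the mapping class group of an oriented surface of genus $g$ with $b$ boundary components and $n$ marked points, all fixed pointwise. Braid groups are linear \cite{Bi,Kr}, and so is $\M_{2,0,0}$ \cite{BB,Ko1}. For $g\ge 3$ the linearity problem is open, although Button has excluded fields of positive characteristic \cite{Bu}.

Formanek and Procesi \cite{FP} proved that $\mathrm{Aut}(F_n)$ is not linear for $n\ge3$ by means of the groups
\[
\mathcal H(G)=\langle\, G\times G,\ t \mid t(x,x)t^{-1}=(1,x),\ x\in G\,\rangle .
\]
In any linear representation of $\mathcal H(G)$, the image of $G\times\{1\}$ is nilpotent-by-abelian-by-finite. The main theorem of Brendle and Hamidi-Tehrani \cite{BH} says that the same is true for any homomorphism $\mathcal H(G)\to\M_{g,b,n}$, so this obstruction is absent from mapping class groups. We begin by showing that no common conjugator $t$ is needed.

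\begin{main}\label{A}
Let $\alpha,\beta\colon G\to\M_{g,b,n}$ be homomorphisms whose images commute. If $\alpha(x)\beta(x)$ is conjugate to $\beta(x)$ for each $x\in G$, then $\alpha(G)$ is virtually abelian.
\end{main}

Our main results concern the representations themselves. The \emph{Torelli group} is the kernel of $\M_{g,b,n}\to\Sp_{2g}(\Z)$. Call a finite-dimensional complex representation \emph{tame} if each composition factor is pulled back from a rational representation of $\Sp_{2g}(\C)$. In a tame representation the Torelli group acts unipotently, so its image is nilpotent.

\begin{main}\label{B}
Let $g\ge4$ and $N<2^g$. Every homomorphism $\M_{g,b,n}\to\mathrm{PGL}_N(\C)$ lifts uniquely to $\mathrm{GL}_N(\C)$, and the lift is tame.
\end{main}

Neither hypothesis can be weakened. A nontrivial projective representation with finite image has no tame lift. The $SU(2)$ quantum representation of level one is such a representation, of dimension $2^g$ \cite{BHMV}. For $g=3$, so is the $7$-dimensional irreducible representation of $\Sp_6(\mathbf F_2)$. For linear representations the threshold grows faster.

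\begin{main}\label{C}
For $g\ge4$, every complex linear representation of $\M_{g,b,n}$ of dimension less than $3^{g-6}$ is tame.
\end{main}

The group $\Sp_{2g}(\mathbf F_3)$ has a Weil representation of dimension $(3^g-1)/2$, so this bound is optimal up to a constant factor. The Torelli group is not nilpotent, and finitely generated fields of characteristic zero embed in $\C$. We therefore obtain the following.

\begin{maincor}
For $g\ge4$, a faithful representation of $\M_{g,b,n}$ over a field of characteristic zero has dimension at least $\max(2^g,3^{g-6})$.
\end{maincor}

The first lower bound of this kind, of order $\sqrt g$, is due to Farb, Lubotzky and Minsky \cite{FLM}. Franks and Handel \cite{FH} and Korkmaz \cite{Ko2} treated dimensions up to $2g$, and Korkmaz obtained the bound $3g-2$ for faithful representations. Kaufmann, Salter, Zhang and Zhong \cite{KSZZ} classified the representations of dimension at most $3g-3$. Brevidelli \cite{Br} raised the bound to $g(g-1)+1$ for one boundary component. The closest work is that of Kim and Wan \cite{KW}. For $b+n\le1$ and $g$ large, they show that irreducible representations of polynomially bounded dimension factor through $\Sp_{2g}(\Z)$, and that the dimension of a faithful representation grows faster than every polynomial. Theorems~\ref{B} and~\ref{C} reach the true exponential range.

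Several of our tools appear in those papers. The vanishing of products of operators $T_a-1$ is studied in \cite{Br} for two factors and in \cite{KW} in general. Kim and Wan also group the handles in pairs, prove a linearity statement close to our Lemma~\ref{one}, and look for a Torelli-fixed vector in the image of the last nonzero product. The main new ingredient is Theorem~\ref{core}, which allows that product to have as many as $g-3$ factors.

We do not decide whether mapping class groups are linear. Nor do we decide whether $(3^g-1)/2$ is the exact threshold in Theorem~\ref{C}, and Theorems~\ref{B} and~\ref{C} say nothing about subgroups of finite index.

Section 2 proves Theorem~\ref{A} and is independent of the rest. In Section 3 we define the degree of a representation and show that pushing subgroups act unipotently when it is small. Section 4 extends this to the Torelli group. Sections 5 and 6 bound the degree in terms of the dimension, proving Theorems~\ref{B} and~\ref{C}.

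\section{The relation of Formanek and Procesi fails elementwise}

As in \cite{BH}, we use Ivanov's theory of pure mapping classes \cite[Chapters 1, 7, 8]{I}. Consider a surface of negative Euler characteristic whose boundary has been replaced by punctures. The kernel $\Gamma_3$ of the action on homology modulo $3$ consists of pure elements. For a subgroup $H\le\Gamma_3$, cut along its canonical reduction system, and let $H_W$ be the restriction of $H$ to a component $W$. Then:
\begin{itemize}
\item every nontrivial normal subgroup of $H_W$ contains a pseudo-Anosov element;
\item the centralizer in $H_W$ of a pseudo-Anosov element is cyclic;
\item the kernel of $H\to\prod_W H_W$ is abelian.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{A}]
Solvable subgroups of mapping class groups are virtually abelian \cite{BLM}, so it suffices to show that $\alpha(G)$ is virtually solvable. We may thus factor out the boundary twists, which are central. We may also assume negative Euler characteristic, since otherwise the group is virtually abelian or is isomorphic to $\M_{1,0,1}$. Passing to a subgroup of finite index in $G$, we assume that $H=\alpha(G)\beta(G)$ lies in $\Gamma_3$.

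Let $p(f)$ be the number of pseudo-Anosov components of a pure class $f$. It is a conjugacy invariant, and $p(f)=\sum_Wp(f|_W)$ for $f\in H$. On each $W$, the restrictions of $\alpha(G)$ and $\beta(G)$ are commuting normal subgroups of $H_W$. Hence one is trivial or both are cyclic. For $x\in[G,G]$ it follows that $\alpha(x)|_W$ or $\beta(x)|_W$ is trivial, and so
\[
p(\beta(x))=p(\alpha(x)\beta(x))=p(\alpha(x))+p(\beta(x)).
\]
Thus the normal subgroup $\alpha([G,G])$ of $H$ has no pseudo-Anosov restriction. It is therefore trivial on every $W$, and hence abelian.
\end{proof}

\section{Pushing subgroups act unipotently in small degree}

From now on modules are finite-dimensional over $\C$, and $S$ is a compact connected surface of genus $g$ with nonempty boundary. Each $\M_{g,b,n}$ is the quotient of some $\M(S)$ by a subgroup of its Torelli group $\I(S)$. We write $\widehat S$ for the closed surface obtained by capping $S$, and $S_{a_1\dots a_k}$ for $S$ cut along $a_1,\dots,a_k$. The mapping class group of a subsurface acts through the inclusion.

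A \emph{handle} is a one-holed torus $h$ with oriented curves $a,b\subset h$ meeting once, positively. Any two ordered systems of $k$ disjoint handles differ by a mapping class. We use the following facts; for the first three see \cite[Chapters 4, 5]{FM}.
\begin{enumerate}
\item[(F1)] In genus at least $2$, the mapping class group is generated by twists about nonseparating curves meeting pairwise at most once. One may take the curves $a_i,b_i$ of a full system of handles, Lickorish's curves $c_i$ (where $a_i,c_i,a_{i+1}$ bound a pair of pants), and curves near the last handle which account for the boundary.
\item[(F2)] In genus at least $3$ the group is perfect. A homomorphism identifying $T_a$ and $T_b$ is trivial if $a,b$ meet once, or if they are disjoint with connected complement.
\item[(F3)] In genus at least $2$, the kernel of capping one boundary component is the \emph{pushing subgroup}, the fundamental group of the unit tangent bundle of the capped surface.
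\item[(F4)] (Johnson \cite{J1,J2,J3}.) Let $Y$ have genus at least $3$ and one boundary component. The genus one bounding pair maps form a conjugacy class of $\M(Y)$ and generate $\I(Y)$. The equivariant surjection $\tau\colon\I(Y)\to\Lambda^3H_1(Y;\Z)$ induces $H_1(\I(Y);\C)\cong\Lambda^3H_1(Y;\C)$. If $c,c'$ cobound a genus one subsurface containing the handle $(a,b)$, then $\tau(T_cT_{c'}^{-1})=\pm\, c\wedge a\wedge b$.
\item[(F5)] (Church and Putman \cite[Proposition 4.5]{CP}, after \cite{P}.) Let $S$ have one boundary component and $g\ge3$, and fix $g$ disjoint handles. Then $\I(S)$ is generated by groups $\I(Y_0)$, where each $Y_0$ has genus $3$ and one boundary component, contains three of the handles, and misses the others.
\end{enumerate}

Given disjoint handles $h_i$ with curves $a_i,b_i$, put
\[
n_i=T_{a_i}-1,\qquad d_i=T_{a_i}-T_{b_i}.
\]
The \emph{degree} of a nonzero $\M(S)$-module $V$ is the largest $k$ for which $n_1\cdots n_k\ne0$ on $V$. It does not increase on passing to a subquotient or to a subsurface.

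\begin{lemma}\label{dn}
If $k\le g-2$ and $d_1\cdots d_k=0$ on $V$, then $n_1\cdots n_k=0$ on $V$.
\end{lemma}

\begin{proof}
We replace the factors one at a time. Suppose that $d_j$ kills
\[
M=n_1\cdots n_{j-1}d_{j+1}\cdots d_kV .
\]
The complement of the handles $h_i$ with $i\le k$, $i\ne j$, has genus at least $3$, and its group preserves $M$. By (F2) it acts trivially, so $n_j$ kills $M$.
\end{proof}

\begin{defn}
A vector $v\in V$ is \emph{$k$-linear}, with respect to $h_1,\dots,h_k$, if
\begin{enumerate}
\item[(L1)] $\M(S_{a_1\dots a_k})$ fixes $v$, and
\item[(L2)] for each $i\le k$, some $\M(h_i)$-map $H_1(h_i;\C)\to V$ takes $[a_i]$ to $v$.
\end{enumerate}
\end{defn}

The model is $[a_1]\otimes\dots\otimes[a_k]\in H_1(\widehat S;\C)^{\otimes k}$. A $0$-linear vector is an invariant vector.

\begin{lemma}\label{exist}
A module of degree $k\le g-2$ contains a nonzero $k$-linear vector.
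\end{lemma}

\begin{proof}
By the maximality of $k$, every nonseparating twist in $S_{a_1\dots a_k}$ fixes $n_1\cdots n_kV$ pointwise. By (F1), all vectors in this space satisfy (L1). In particular $T_{a_j}$ fixes them for $j\le k$.

Put $x=n_j$ and $y=T_{b_j}-1$. On the $\M(h_j)$-module $M_j=\prod_{i\ne j}n_i\,V$ we have $x^2=0$, and so $y^2=0$ by conjugacy. The braid relation becomes
\begin{equation}\label{braid}
x+xyx=y+yxy .
\end{equation}
Multiplying on the left by $x$ shows that $p_j=-xy$ is idempotent on $M_j$. If $v\in p_jM_j$ and $u=yv$, then $xv=0$, $yu=0$ and $xu=-v$. This is (L2) for $h_j$.

It remains to see that $p_1\cdots p_k\ne0$, since any vector in its image is then $k$-linear. Suppose that $p_j$ kills $M=p_1\cdots p_{j-1}n_{j+1}\cdots n_kV\subset M_j$. Then \eqref{braid} gives $x=y$ on $M$. As in Lemma~\ref{dn}, it follows that $n_j$ kills $M$. So $p_1\cdots p_k=0$ would imply $n_1\cdots n_k=0$.
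\end{proof}

Given $h_1,\dots,h_k$, let $X_i$ be the complement in $S$ of all these handles except $h_i$.

\begin{lemma}\label{one}
Let $v\in V$ be $k$-linear with $1\le k\le g-1$, and suppose that $V$ has no nonzero $(k-1)$-linear vector. If $f_r\in\M(X_i)$ and $\lambda_r\in\C$ satisfy $\sum\lambda_rf_r[a_i]=0$ in $H_1(\widehat S;\C)$, then $\sum\lambda_rf_rv=0$. In particular, every element of $\M(X_i)$ which lies in $\I(S)$ fixes $v$.
\end{lemma}

\begin{proof}
Take $i=1$ and let $Z=S_{a_2\dots a_k}$, so that $X_1\subset Z$. By (L1), setting $F(f(a_1))=fv$ for $f\in\M(Z)$ defines a function on the oriented nonseparating curves of $Z$. By (L1) and (L2), it changes sign with the orientation, and
\[
T_zF(c)=F(c)+\langle z,c\rangle F(z)
\]
whenever $z$ and $c$ meet at most once. Here the intersection form is signed so that the same formula holds for homology classes.

Let $\mathcal C$ be a set of curves in $Z$ as in (F1). Let $E\subset V\oplus H_1(\widehat S;\C)$ be spanned by the pairs $(F(c),[c])$ with $c\in\mathcal C$. For $z\in\mathcal C$ and $(m,u)\in E$ we have
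\[
T_z(m,u)=(m,u)+\langle z,u\rangle\,(F(z),[z]).
\]
So $E$ is an $\M(Z)$-submodule, and it contains $(F(c),[c])$ for every nonseparating $c$. Moreover, $\M(Z)$ fixes each element of $E$ of the form $(m,0)$. Hence $\M(Z)$ fixes $w=\sum\lambda_rf_rv$. The $f_r$ commute with $\M(h_l)$ for $2\le l\le k$, so $w$ also satisfies (L2) for these handles. Thus $w$ is $(k-1)$-linear, and $w=0$.
\end{proof}

\begin{cor}\label{push}
Let $g\ge2$, and let $V$ have degree at most $g-2$. Then the pushing subgroup $\Pi$ of any boundary component acts trivially on each composition factor of $V$.
\end{cor}

\begin{proof}
We may assume that $V$ is irreducible. Take a nonzero $k$-linear vector $v$ with $k$ as small as possible; $k\le g-2$ by Lemma~\ref{exist}. If $k=0$, then $V$ is trivial. Otherwise, the fundamental group of the capped surface is generated by loops which each meet at most one of $h_1,\dots,h_k$. So $\Pi$ is generated by elements lying in the groups $\M(X_i)$, and it fixes $v$ by Lemma~\ref{one}. The vectors fixed by the normal subgroup $\Pi$ form a submodule, which must be $V$.
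\end{proof}

\section{Representations of small degree are tame}

\begin{thm}\label{core}
If $g\ge4$, every $\M(S)$-module of degree at most $g-3$ is tame.
\end{thm}

It is enough to treat an irreducible module $V$, with representation $\rho$. By Corollary~\ref{push}, applied to one boundary component at a time, $\rho$ factors through $\M(\widehat S)$. So we assume in this section that $S$ has one boundary component. We first deal with Torelli groups of proper subsurfaces.

\begin{lemma}\label{sub}
Nonseparating twists act unipotently on $V$. So does $\I(Y)$, for every subsurface $Y$ with one boundary component and genus between $3$ and $g-1$.
\end{lemma}

\begin{proof}
Choose a handle $h$ disjoint from $Y$, with curves $a,b$ and complement $Z$. Let $\M(Z)$ act on $\End(V)$ by conjugation. We will show that this module is tame. Tameness is preserved by subquotients, extensions and tensor products.

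Let $\Pi\le\M(S_a)$ be the pushing subgroup of one of the two new boundary components. The surface $S_a$ has genus $g-1$, so $\Pi$ acts unipotently on $V$ by Corollary~\ref{push}. The span $J$ of the operators $\rho(f)-1$, $f\in\Pi$, is therefore a nilpotent algebra. Since $Z\subset S_a$, the group $\M(Z)$ normalizes $\Pi$, and $J^r/J^{r+1}$ is a quotient of $H_1(\Pi;\C)^{\otimes r}$. By (F3), the composition factors of $H_1(\Pi;\C)$ are $H_1(\widehat Z;\C)$ and trivial modules. So $J$ is tame. As $T_b$ commutes with $\M(Z)$, the unital algebra generated by $J$ and $\rho(T_b)$ is also tame.

This algebra contains $\rho(\Lambda)$, where $\Lambda\le\M(S)$ is generated by $T_b$ and the image of $\Pi$. We claim that $\Lambda=\M(S)$. Take generators as in (F1) with $h_1=h$, and with the pair of pants bounded by $a,c_1,a_2$ on the side of $a$ that defines $\Pi$. Then $\Lambda$ contains $T_a$, $T_b$ and $T_{c_1}T_{a_2}^{-1}$. All generators other than $T_a,T_b,T_{c_1}$ lie in $\M(Z)$. So $\Lambda$ and $\M(Z)$ generate $\M(S)$. Since $\M(Z)$ normalizes $\Lambda$, the subgroup $\Lambda$ is normal. It contains $T_a$, which proves the claim. By Burnside's theorem, $\End(V)$ is tame.

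It follows that a nonseparating twist in $Z$ has a single eigenvalue on $V$. That eigenvalue is $1$, since the vector given by Lemma~\ref{exist} is fixed by a nonseparating twist. It also follows that the image of $\I(Y)$ in $\mathrm{PGL}(V)$ is a unipotent group. So $\I(Y)$ acts by one and the same character on all its composition factors in $V$. Bounding pair maps are products of commuting unipotent operators, and by (F4) this character is trivial.
\end{proof}

Now fix a nonzero $k$-linear vector $v\in V$ with $k$ as small as possible, so that $k\le g-3$. Extend $h_1,\dots,h_k$ to a system of $g$ handles, and call the added handles \emph{spare}.

\begin{lemma}\label{fixed}
Each group $\I(Y_0)$ in \textup{(F5)} fixes $v$.
\end{lemma}

\begin{proof}
The case $k=0$ is clear. Suppose that $Y_0$ contains exactly $j$ of $h_1,\dots,h_k$, renumbered as $h_1,\dots,h_j$. If $j\le1$, Lemma~\ref{one} applies. So let $j$ be $2$ or $3$. Enlarge $Y_0$ to a subsurface $Y$ with one boundary component and genus $j+2\le g-1$, which contains $h_1,\dots,h_j$ and two spare handles and misses the other handles. Then $H=H_1(Y;\C)$ has a symplectic basis
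\[
a_1,b_1,\dots,a_j,b_j,\ x,y,\ x',y' .
\]
We omit the sign $\wedge$ in monomials of $\Lambda^3H$. Let $\Sp$ be the integral symplectic group of $H$, and let $P$ be the subgroup fixing $a_1,\dots,a_j$. It is the image of $\M(Y_{a_1\dots a_j})$.

Let $M$ be the $\M(Y)$-module generated by $v$, let $I$ be the augmentation ideal of $\C[\I(Y)]$, and put $M_r=I^rM/I^{r+1}M$. By Lemma~\ref{sub}, $I^rM=0$ for large $r$. By (F4), the rule $\tau(f)\cdot m=(f-1)m$ defines $\Sp$-equivariant surjections
\[
\Lambda^3H\otimes M_r\longrightarrow M_{r+1}.
\]
The class $\bar v$ of $v$ generates $M_0$ and is fixed by $P$. Hence
\[
K=\{\xi\in\Lambda^3H:\xi\cdot\bar v=0\}
\]
is $P$-invariant. For $u\in\{x,y,x',y'\}$ and $l\le j$, the group $P$ contains an element $q$ which takes $u$ to $u+a_l$ and moves no other basis vector except $b_l$. Applying $q-1$ gives the following rule.
\begin{enumerate}
\item[$(*)$] If a monomial in $K$ involves $u$ but not $b_l$, then the monomial obtained by replacing $u$ with $a_l$ lies in $K$.
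\end{enumerate}

\medskip\noindent\textbf{Step 1.} \emph{$K$ contains the monomials involving at most one of $b_1,\dots,b_j$.}
By symmetry, consider those not involving $b_2,\dots,b_j$. The monomials in $a_1,b_1,x,y,x',y'$ are Johnson images of Torelli elements of a genus three subsurface of $Y\cap X_1$. They lie in $K$ by Lemma~\ref{one}. The rest follow by at most two applications of $(*)$.

\medskip\noindent\textbf{Step 2.} \emph{$K$ contains the monomials involving exactly two of $b_1,\dots,b_j$.}
Say these are $b_1$ and $b_2$. The curve $b_1$ and its band sum with $\partial h_2$ form a bounding pair in $Y\cap X_1$. So $\xi=b_1a_2b_2$ lies in $K$ by Lemma~\ref{one}, and likewise $b_1a_1b_2\in K$.

Let $r\in\Sp$ exchange $(a_2,b_2)$ with $(x,y)$. Let $s\in\Sp$ send $a_2$ to $a_2+x$ and $y$ to $y-b_2$, fixing the other basis vectors. Both are induced by mapping classes of $Y\cap X_2$, and $sa_2=a_2+ra_2$. Thus $s\bar v=\bar v+r\bar v$ by Lemma~\ref{one}. Applying $s$ to $\xi\cdot\bar v=0$ gives
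\[
0=(s\xi)\cdot\bar v+r\bigl((r^{-1}s\xi)\cdot\bar v\bigr).
\]
The last term vanishes by Step 1, because $r^{-1}s\xi=b_1(x+a_2)y$. So $s\xi-\xi=b_1xb_2$ lies in $K$. Using $P$ we may replace $x$ by $y$, $x'$ or $y'$, and by $(*)$ also by $a_3$ when $j=3$.

\medskip\noindent\textbf{Step 3.}
If $j=2$, then $K=\Lambda^3H$. So $M_1=0$, whence $IM=0$ and we are done. Let $j=3$. Then $M_1$ is generated over $\Sp$ by $w=b_1b_2b_3\cdot\bar v$. The group $P$ preserves the coefficient of $b_1b_2b_3$ in elements of $\Lambda^3H$, so it fixes $w$. Let $\sigma\in\M(h_1)$ take $a_1$ to $b_1$. By (L2) we have $T_{b_1}\bar v=\bar v\pm\sigma\bar v$, and by Step 2
\[
T_{b_1}w=w\pm\sigma(a_1b_2b_3\cdot\bar v)=w .
\]
The same holds for $T_{b_2}$ and $T_{b_3}$. By (F1), these three twists and $P$ generate $\Sp$. Hence $M_1=\C w$, with trivial action.

Choose $f\in\I(Y_0)$ with $\tau(f)=b_1b_2b_3$, and a genus one bounding pair map $f'$ supported in $Y\setminus Y_0$ with $\tau(f')=\pm xx'y'$. Then $f'$ commutes with $f$ and fixes $v$, so $(f'-1)(f-1)v=0$. This says that $\tau(f')\cdot w=0$. The orbit of $\tau(f')$ spans $\Lambda^3H$ by (F4), and $w$ is invariant. Therefore $M_2=0$, and $IM=M_1$ is a trivial $\M(Y)$-module.

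Finally, take any $f\in\I(Y_0)$, and let $Z=S_{a_4\dots a_k}$. We have just shown that $\M(Y)$ fixes $(f-1)v$. So does $\M(Z\setminus Y_0)$, which commutes with $f$ and fixes $v$. By (F1), with the handles of $Y_0$ listed first and the other two handles of $Y$ next, these two groups generate $\M(Z)$. Also $(f-1)v$ satisfies (L2) for $h_4,\dots,h_k$. It is thus $(k-3)$-linear, and it vanishes by the choice of $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{core}]
By (F5) and Lemma~\ref{fixed}, the normal subgroup $\I(S)$ fixes $v$. So it acts trivially on the irreducible module $V$, and $\rho$ factors through $\Sp_{2g}(\Z)$. By superrigidity (\cite[\S16]{BMS}, \cite[Chapter VIII]{Ma}), $\rho$ agrees on a subgroup of finite index with a rational representation $\rho_0$ of $\Sp_{2g}(\C)$. For a nonseparating twist $T$, the operators $\rho(T)$ and $\rho_0(T)$ are unipotent, the first by Lemma~\ref{sub}. Their $m$th powers agree for some $m\ge1$, so they are equal. Hence $\rho=\rho_0$.
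\end{proof}

\section{Projective representations of dimension less than $2^g$ are tame}

Call an element $x$ of a finite-dimensional algebra $R$ \emph{$q$-wide} if there are orthogonal idempotents $e_1,\dots,e_q\in R$ with $x\in Re_lR$ for every $l$. The $q$-wide elements span a two-sided ideal $W_q$.

\begin{lemma}\label{wide}
Let $R_1,\dots,R_m$ be commuting unital subalgebras of $\End(V)$, and let $x_i\in W_{q_i}(R_i)$. If $x_1\cdots x_m\ne0$, then $\dim V\ge q_1\cdots q_m$.
\end{lemma}

\begin{proof}
Expanding the product, we may assume that $x_i$ is $q_i$-wide, with idempotents $e_{i,l}$. For every choice of indices, $x_1\cdots x_m$ lies in the ideal generated by $e_{1,l_1}\cdots e_{m,l_m}$. These $q_1\cdots q_m$ idempotents are therefore nonzero, and they are orthogonal.
\end{proof}

\begin{lemma}\label{braids}
Let $R$ be a finite-dimensional quotient of the group algebra of the braid group $B_r$. Then $\sigma_1-\sigma_2\in W_2$ if $r=3$, and $\sigma_1-\sigma_2\in W_4$ if $r=6$.
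\end{lemma}

\begin{proof}
Write $1\in R$ as a sum of orthogonal primitive idempotents. For two distinct summands $e,e'$ we have $eRe'\subset W_2$. So $R/W_2$ is a product of local algebras, and its group of units is nilpotent. A nilpotent quotient of $B_3$ has cyclic abelianization and is therefore cyclic. Thus $\sigma_1=\sigma_2$ in $R/W_2$.

A simple module of dimension $q$ accounts for $q$ of the summands, all conjugate and hence $q$-wide. So the simple modules of $R/W_4$ have dimension at most $3$. For $B_6$, such modules are one-dimensional by Formanek's classification \cite{Fo}. The image of $B_6$ in $R/W_4$ is then solvable. Since $[B_6,B_6]$ is perfect \cite{GL}, the image is abelian, and again $\sigma_1=\sigma_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Consider first a homomorphism $\rho\colon\M(S)\to\mathrm{PGL}(V)$ with $\dim V<2^g$. If $c$ is nonseparating, a lift of $\rho(T_c)$ commutes with the lifts of all elements of $\rho(\M(S_c))$. Indeed, the commutator defines a character of $\M(S_c)$, which is perfect because $g\ge4$. After rescaling, lifts of the twists along a chain of nonseparating curves therefore satisfy the braid group relations.

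Choose $\lfloor g/2\rfloor$ disjoint genus two subsurfaces, each containing a chain of five curves. If $g$ is odd, add a disjoint handle, with its chain of two curves. We obtain $m=\lceil g/2\rceil$ commuting actions of $B_6$ or $B_3$ on $V$. Let $h_i$ be the handle given by the first two curves of the $i$th chain, and define $d_i$ using the chosen lifts. If $d_1\cdots d_m\ne0$, Lemmas~\ref{wide} and~\ref{braids} give $\dim V\ge2^g$. So there is $D\le m-1\le g-3$ with
\[
M=d_1\cdots d_DV\ne0,\qquad d_{D+1}M=0 .
\]

The complement $Z$ of $h_1,\dots,h_D$ has genus at least $3$. The group $\M(Z)$ acts projectively on $M$, and by (F2) this action is trivial. So $\M(Z)$ preserves a line in $V$, and the obstruction class in $H^2(\M(S);\C^*)$ to lifting $\rho$ restricts to zero on $\M(Z)$. Harer stability, in the form \cite[Theorem 1.1]{W}, shows that $H_2(\M(Y);\Z)\to H_2(\M(S);\Z)$ is onto for a subsurface $Y\subset Z$ of genus $3$ with one boundary component. Since $H^2(\,\cdot\,;\C^*)=\mathrm{Hom}(H_2(\,\cdot\,;\Z),\C^*)$, the obstruction vanishes. Thus $\rho$ lifts, uniquely because $\M(S)$ is perfect.

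Passing to the linear lift changes each $d_i$ only by a nonzero scalar. By Lemma~\ref{dn} the lift has degree at most $D\le g-3$, and by Theorem~\ref{core} it is tame.

For a general $\M_{g,b,n}$, pull back to $\M(S)$. The kernel of $\M(S)\to\M_{g,b,n}$ acts in the lift by scalars. It lies in $\I(S)$, so it also acts unipotently. Hence it acts trivially, and the lift descends.
\end{proof}

\section{Linear representations of dimension less than $3^{g-6}$ are tame}

We will show that each handle multiplies the dimension of a non-tame module by at least three. Two lemmas are needed. The first says that tame modules of high degree are large.

\begin{lemma}\label{weights}
If $d_1\cdots d_k\ne0$ on a tame module $M$, then $\dim M\ge(3^k-1)/2$.
\end{lemma}

\begin{proof}
Let $R_i\subset\End(M)$ be the algebra generated by $\M(h_i)\cong B_3$. Choose an idempotent $e_i\in R_i$ which is the identity on the nontrivial simple modules and zero on the trivial one. The image of $B_3$ in $R_i/R_ie_iR_i$ is unipotent, hence cyclic, so $d_i\in R_ie_iR_i$. The idempotent $e_1\cdots e_k$ is thus nonzero on $M$, and so on some composition factor $L$.

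The rational representation $L$ then contains a tensor product of nontrivial representations of the $k$ copies of $\mathrm{SL}_2(\C)$. So it has a weight $\mu$ whose first $k$ coordinates are nonzero. Every vector in $\{0,\pm1\}^k\times\{0\}$ lies in the convex hull of the Weyl orbit of $\mu$. Those whose coordinate sum has the same parity as that of $\mu$ are therefore weights of $L$, and there are at least $(3^k-1)/2$ of them.
\end{proof}

The second lemma excludes the identities satisfied by a two-dimensional representation of a handle group.

\begin{lemma}\label{clifford}
Let $Y$ have genus $3$ and one boundary component, and let $U$ be an $\M(Y)$-module. Suppose there are scalars $m,\delta,\kappa$ such that the operators $\gamma_c=T_c-m$ satisfy
\[
\gamma_a^2=\delta,\qquad \gamma_a\gamma_b+\gamma_b\gamma_a=2\kappa
\]
whenever $a$ and $b$ meet once. Then $\M(Y)$ acts trivially.
\end{lemma}

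\begin{proof}
Suppose not. Take a chain $a,b,c$ whose regular neighborhood is bounded by a genus one bounding pair $p,q$. The relations give
\[
\gamma_b\gamma_a\gamma_c-\gamma_a\gamma_c\gamma_b=2\kappa(\gamma_c-\gamma_a).
\]
The left side is symmetric in $a,c$ and the right side is antisymmetric. Since $\gamma_a\ne\gamma_c$ by (F2), we get $\kappa=0$. The braid relation now reads $(m^2+\delta)(\gamma_a-\gamma_b)=0$. So $\delta=-m^2$, and $m\ne0$ because twists are invertible.

For nonseparating $z$, write $T_z=m(1+j_z)$. Then $j_z^2=-1$, and the operators $j$ of two curves meeting once anticommute. With $\nu=2m^2$ we compute
\[
T_z^2=\nu j_z,\qquad T_aT_bT_a=2m^3(j_a+j_b),\qquad (T_aT_bT_a)^4=\nu^6 .
\]
The involution $\epsilon=j_aj_c$ commutes with $T_a,T_b,T_c$. Both signs occur as its eigenvalues, since it anticommutes with $j_z$ for a curve $z$ meeting $a$ once and missing $c$.

Consider the chain relation $(T_aT_bT_c)^4=T_pT_q$. Where $\epsilon=-1$ we have $T_c=T_a$, and the left side is $\nu^6$. Where $\epsilon=1$ we have $T_cT_a=\nu$, and the left side is conjugate to $(\nu T_b)^4=-\nu^6$. So the eigenvalues of $T_pT_q$ are exactly $\pm\nu^6$. On the other hand, $T_pT_q$ equals $\nu$ where $j_p=-j_q$, and has eigenvalues among $\pm i\nu$ where $j_p=j_q$. It follows that $\nu^5=\pm i$ and that $j_p=j_q$ on all of $U$.

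Thus $T_pT_q^{-1}$ acts trivially, and by (F4) so does $\I(Y)$. In particular the separating twist $(T_aT_bT_a)^4$ acts trivially, so $\nu^6=1$. But $\nu^5=\pm i$ then gives $\nu=\mp i$ and $\nu^6=-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
We use induction on $g$. For $g\le16$ we have $3^{g-6}\le2^g$, and Theorem~\ref{B} applies. Let $g\ge17$, and suppose that $V$ is a non-tame $\M(S)$-module with $\dim V<3^{g-6}$. By Theorem~\ref{core} and Lemma~\ref{dn}, we have $d_1\cdots d_{g-2}\ne0$.

Let $Y$ be a genus three subsurface with one boundary component, containing $h_1,h_2,h_3$ and missing the other handles. Let $Z$ and $Z'\subset Z$ be the complements of $h_1$ and $Y$. The $\M(Z')$-module $d_1V$ is not killed by $d_4\cdots d_{g-2}$, and its dimension is less than $(3^{g-5}-1)/2$. By Lemma~\ref{weights} it is not tame.

In the algebra generated by $\M(Z)$ on $V$, choose an idempotent $e$ which has rank one on each non-tame simple module and vanishes on the tame ones. For an $\M(Z)$-submodule $M\subset V$, the dimension of $eM$ is the number of non-tame composition factors of $M$. By induction each such factor has dimension at least $3^{g-7}$. Hence $U=eV$ has dimension at most $2$. Define $e'$ and $U'=e'V$ in the same way from $Z'$. Then $U$ is an $\M(h_1)$-module and $U'$ is an $\M(Y)$-module. Moreover $d_1U'=e'd_1V\ne0$.

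If $x\in\C[\M(h_1)]$ kills $U$, then $exV=0$. So $xV$ is tame over $\M(Z)$, hence over $\M(Z')$, and $x$ kills $U'$. Taking $x=d_1$ shows that $\dim U=2$. Let $2m$ be the common trace of $T_{a_1}$ and $T_{b_1}$ on $U$. Squares and anticommutators of traceless $2\times2$ matrices are scalar. So the identities of Lemma~\ref{clifford} hold for the pair $a_1,b_1$ on $U$, and therefore on $U'$. By conjugation in $\M(Y)$, they hold on $U'$ for all pairs of curves in $Y$ meeting once. Thus $\M(Y)$ acts trivially on $U'$, contradicting $d_1U'\ne0$.
\end{proof}

\end{document}
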